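\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheoremstyle{colon}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewenvironment{proof}{\par\medskip\noindent{\bf Proof:}\ }%
{\ $\blacksquare$\par\medskip}
\newcommand{\step}[1]{\par\medskip{\bf Step #1:}\ }

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\Jac}{\operatorname{Jac}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}

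\begin{document}

\begin{center}
{\LARGE\bf Large deformations of Hopf manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
{\bf Abstract}\\
A Hopf manifold is the quotient of $\C^n\setminus 0$, $n\geq 2$, by the
cyclic group generated by a holomorphic contraction. Small deformations
of a Hopf manifold are known to be Hopf. We prove that this holds for
all deformations: if one fibre of a connected family of compact complex
manifolds is Hopf, then so is every fibre. Thus the Hopf structures on
$S^1\times S^{2n-1}$ form an open and closed subset of the space of all
complex structures. The case $n=2$ is due to Kodaira, and the theorem
contains Siu's theorem on the nondeformability of projective space.
The corresponding statement for Vaisman manifolds and for locally
conformally K\"ahler manifolds with potential is false.

\smallskip
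{\bf Keywords:} Hopf manifold, deformation limit, $\C^*$-action,
locally conformally K\"ahler.

{\bf 2020 Mathematics Subject Classification:} 32G05, 32M25, 53C55.
\end{quote}

\tableofcontents

\section{Introduction}

Hopf manifolds are the oldest examples of compact complex manifolds
without a K\"ahler metric. One takes an automorphism $\gamma$ of $\C^n$
whose iterates contract everything to the origin, and divides
$\C^n\setminus 0$ by the group it generates. The quotient is
diffeomorphic to $S^1\times S^{2n-1}$. The map $\gamma$ is not required
to be linear; see Subsection \ref{sub_hopf} for details.

Deformations of Hopf manifolds were already considered by Kodaira and
Spencer (\cite{KS}). The local theory was completed by Haefliger
(\cite{Ha}), who described the versal families. In particular, a small
deformation of a Hopf manifold is Hopf. This leaves the question whether
a large deformation can lead out of the class or, equivalently, whether
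a limit of Hopf manifolds can be something else.

For $n=2$ it cannot, because Kodaira proved that every complex structure
on $S^1\times S^3$ is Hopf (\cite{Ko}). In higher dimensions there is no
such classification, and Brieskorn and Van de Ven found complex
structures on $S^1\times S^{2n-1}$ which are not Hopf (\cite{BV}).
For families of principal elliptic bundles whose general base is
$\PP^{n-1}$, the question reduces to the Kodaira--Spencer problem on the
limits of projective space, solved by Siu (\cite{Siu}). As far as we
know, the general case has remained open for every $n\geq 3$.
We settle it here: every deformation of a Hopf manifold is Hopf
(Theorem \ref{main}).

A natural attempt is to use metrics. Hopf manifolds are the basic
examples of locally conformally K\"ahler (LCK) manifolds with potential,
and this class is stable under small deformations (\cite{OV}).
However, it is not closed under limits, as the following example shows.

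Let $S_t$ be the standard family of ruled surfaces with
$S_t\cong\PP^1\times\PP^1$ for $t\neq 0$ and with the Hirzebruch surface
$\mathbb F_2$ as $S_0$. Remove the zero section from the canonical
bundle of $S_t$ and divide by the fibrewise multiplication by $2$.
We get a holomorphic family of compact threefolds $X_t$, fibred over $S_t$
in elliptic curves $E$. For $t\neq0$ the canonical bundle of $S_t$ is
negative, so $X_t$ is a Vaisman manifold, in particular LCK with
potential. The limit $X_0$ has no LCK metric at all. Indeed,
$b_1(X_0)=1$, and $H^1(X_0,\R)$ restricts injectively to $E$. The preimage
of the $(-2)$-curve of $S_0$ is the K\"ahler surface $\PP^1\times E$.
By Vaisman's theorem (\cite{Va}), the Lee form of an LCK metric
would be exact on this surface, hence on $X_0$. Then $X_0$ would be
K\"ahler, which is impossible with $b_1=1$.

So we work with functions and vector fields, and assume nothing about
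metrics on the limit. We show that the universal cover of the limit
inherits a weighted Euler field $\xi$, that $\xi$ generates a proper
$\C^*$-action, and that it inherits a field $\delta$ which is a limit of
translations. An integrality argument forces $\xi-\delta$ to vanish
somewhere. Near this zero the coordinates of the approximating
manifolds cannot degenerate, and this is enough to make them converge
everywhere.

Taking limits of vector fields and studying their orbits on the central
fibre is the method of Siu (\cite{Siu}) and Hwang (\cite{Hw}).
Vector fields of negative weight were used to characterize projective
space by Mori--Sumihiro and Wahl (\cite{MS}, \cite{Wa}), under an
ampleness assumption which we do not have. Other borrowed techniques are
credited where they occur.

\medskip

Section \ref{sec_hopf} fixes the definitions and states the main theorem
and its corollaries. Section \ref{sec_osel} records the form of the
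Oseledets theorem that we need. Section \ref{sec_lim} contains two
elementary facts about passing to the limit. In Section \ref{sec_neg} we
find the zero of $\xi-\delta$, and in Section \ref{sec_proof} we
construct $\xi$ and $\delta$ and prove the main theorem.

\section{Hopf manifolds and their deformations}\label{sec_hopf}

\subsection{Hopf manifolds}\label{sub_hopf}

Throughout, $n\geq 2$.

\begin{definition}
A {\bf contraction} is a holomorphic automorphism $\gamma$ of $\C^n$
fixing $0$ whose iterates converge to $0$ uniformly on compact sets.
A {\bf Hopf manifold} is a complex manifold biholomorphic to
$(\C^n\setminus 0)/\langle\gamma\rangle$ for a contraction $\gamma$.
\end{definition}

\begin{remark}
A Hopf manifold $X$ is compact, with $\pi_1(X)=\Z$ and $H^2(X,\Z)=0$.
The eigenvalues $\lambda_1,\dots,\lambda_n$ of $d_0\gamma$ satisfy
$0<|\lambda_j|<1$. By the Hartogs theorem, $X$ determines $\gamma$ up to
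conjugation, so the number
\[ \Jac(X):=|\lambda_1\cdots\lambda_n|\in\,]0,1[ \]
depends only on $X$.
\end{remark}

\begin{theorem}[Poincar\'e--Dulac; see \cite{St}, \cite{Be}]\label{PD}
In suitable global holomorphic coordinates $z_1,\dots,z_n$ on $\C^n$,
a contraction is a polynomial automorphism whose linear part is
triangular with diagonal $\lambda_1,\dots,\lambda_n$, and whose $j$-th
component contains only monomials $z^\alpha$ with
$\lambda^\alpha=\lambda_j$.
\end{theorem}

We call such coordinates {\bf normal}. In normal coordinates,
\begin{equation}\label{volume}
\gamma^*(dz_1\wedge\dots\wedge dz_n)=
\lambda_1\cdots\lambda_n\,dz_1\wedge\dots\wedge dz_n .
\end{equation}

\begin{example}
Fix $0<|\lambda|<1$. The contractions
$(z_1,z_2)\mapsto(\lambda z_1,(\lambda^2+t)z_2+z_1^2)$ are linearizable
for small $t\neq0$, but not for $t=0$. Thus arbitrarily chosen normal
coordinates need not converge in a family, and nonlinear contractions
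have to be allowed.
\end{example}

\subsection{Deformations of Hopf manifolds}

\begin{definition}
A {\bf family} of compact complex manifolds is a proper smooth
holomorphic map $\pi:\mathcal X\to S$ of complex spaces with connected
fibres $X_t:=\pi^{-1}(t)$.
\end{definition}

We use the following consequence of the description of versal families.

\begin{theorem}[\cite{Ha}]\label{open}
In any family, the set of $t\in S$ for which $X_t$ is a Hopf manifold
is open.
\end{theorem}

Our main theorem says that this set is also closed.

\begin{theorem}\label{main}
Let $\mathcal X\to S$ be a family of compact complex manifolds over a
connected base. If one fibre is a Hopf manifold, then all fibres are
Hopf manifolds.
\end{theorem}

The proof is given in Section \ref{sec_proof}. Holomorphic dependence on
the parameter is not essential.

\begin{corollary}\label{smooth}
In the space of complex structures on a compact manifold $M$, with the
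$C^\infty$-topology, the Hopf structures form an open and closed subset.
\end{corollary}

\begin{proof}
Let $I$ be any complex structure. By Kuranishi's theorem (\cite{Ku}),
all complex structures close enough to $I$ are isomorphic to fibres of
one family with connected base. By Theorem \ref{main}, either all of them
are Hopf or none is.
\end{proof}

\begin{corollary}
There are complex structures on $S^1\times S^5$ which are homotopic to a
Hopf structure as almost complex structures, but are not deformation
equivalent to any Hopf manifold.
\end{corollary}

\begin{proof}
Following \cite{BV}, take the hypersurface
$z_1^2+z_2^2+z_3^2+z_4^3=0$ in $\C^4\setminus 0$ and divide it by a real
weighted dilation. The quotient is diffeomorphic to $S^1\times S^5$.
It is not Hopf, because its universal cover is completed to a normal
Stein space by a singular point. By Theorem \ref{main}, it cannot be
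deformed to a Hopf manifold. On the other hand, $S^1\times S^5$ is
parallelizable, so its almost complex structures with a given orientation
are maps to $SO(6)/U(3)=\PP^3$. Up to homotopy these are classified by
$H^2(S^1\times S^5,\Z)=0$. Both orientations carry Hopf structures.
\end{proof}

\begin{remark}
We do not use Siu's theorem, and it follows from Theorem \ref{main}.
Let $S_t$ be a family over the disc with $S_t\cong\PP^{n-1}$ for
$t\neq0$, and let $L$ be an $n$-th root of the relative canonical bundle.
Let $L_t^\times$ be the complement of the zero section in $L|_{S_t}$.
Theorem \ref{main}, applied to $L_t^\times/\langle2\rangle$, gives
$L_0^\times\cong\C^n\setminus0$. The fibrewise $\C^*$-action extends to
$\C^n$ and contains a contraction, so it is linearizable. It is free
away from $0$, hence $S_0\cong\PP^{n-1}$.
\end{remark}

\section{The Oseledets theorem}\label{sec_osel}

We shall need the two-sided multiplicative ergodic theorem, in the
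following form.

\begin{theorem}[\cite{Os}]\label{osel}
Let $\phi_t$ be a continuous flow on a compact manifold $M$, and $\mu$ an
ergodic invariant probability measure. Let $A_t$ be a continuous flow of
automorphisms of a Hermitian vector bundle $J$, covering $\phi_t$.
For $x\in M$ and $\chi\in\R$, put
\[ E_\chi(x):=\{v\in J_x\ :\ |A_tv|\leq e^{\chi t+o(|t|)}
\text{ as } t\to+\infty \text{ and as } t\to-\infty\}. \]
Then $J_x=\bigoplus_\chi E_\chi(x)$ for $\mu$-almost every $x$.
\end{theorem}

\section{Passing to the limit}\label{sec_lim}

\subsection{Functions and vector fields on a cyclic cover}\label{sub_set}

Let $M$ be a compact connected manifold and $Y\to M$ a connected infinite
cyclic cover with deck generator $\gamma$. Fix a Riemannian metric on
$M$ and a smooth function $h:Y\to\R$ with $h\circ\gamma=h-1$. This
function is proper. Let $I_k\to I$ be a $C^\infty$-convergent sequence of
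complex structures on $M$. Convergence on $Y$ will always mean
$C^\infty$-convergence on compact sets.

\begin{claim}\label{montel}
Let $p_k$ be monic polynomials of degree $N$ converging to a polynomial
$p$ with $p(0)\neq0$. Let $f_k$ be $I_k$-holomorphic functions, or vector
fields, on $Y$ such that $p_k(\gamma^*)f_k=0$. If the $L^2$-norms of
$f_k$ on $\{0\leq h\leq N\}$ are bounded, then a subsequence converges
to an $I$-holomorphic $f$ with $p(\gamma^*)f=0$.
\end{claim}

\begin{proof}
The equation expresses $f_k$ on a slab $\{j\leq h\leq j+1\}$ through its
values on the $N$ preceding slabs, and also through its values on the $N$
following slabs. The coefficients are bounded uniformly for large $k$.
Hence $f_k$ is bounded in $L^2$ on each compact set. The interior elliptic
estimates for the Cauchy--Riemann operators of $I_k$ are uniform in $k$,
and they bound all derivatives.
\end{proof}

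\subsection{Fixed points of compact groups}

The next statement is Bochner's linearization argument (\cite{Bo}),
applied to a sequence of actions.

\begin{claim}\label{fixed}
Let $G$ be a compact Lie group and $U$ a neighbourhood of a point $y$ in
a manifold $Y$. For each $k$, let $G$ act smoothly, by maps $\tau_{g,k}$,
on a manifold containing $Y$ as an open subset. Assume that the
restrictions $\tau_{g,k}|_U$ take values in $Y$ and converge in $C^1$,
uniformly in $g$, to maps $\tau_g$ with $\tau_g(y)=y$. Then for large $k$
the $k$-th action has a fixed point $y_k$, with $y_k\to y$. If the
$\tau_g$ are holomorphic, they are linear in suitable holomorphic
coordinates centred at $y$.
\end{claim}

\begin{proof}
Work in a chart centred at $y$, holomorphic in the last case. The group
law passes to the limit near $y$, so $L_g:=d_y\tau_g$ is a representation
of $G$. Near $y$, define
$\psi_k:=\int_GL_g^{-1}\circ\tau_{g,k}\,dg$. Then
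$\psi_k\circ\tau_{g,k}=L_g\circ\psi_k$. The $\psi_k$ converge in $C^1$ to
a map $\psi$ with $\psi(y)=0$ and $d_y\psi=\operatorname{Id}$, which
linearizes the $\tau_g$. For large $k$, the map $\psi_k$ is injective
on a fixed neighbourhood of $y$ and has a zero $y_k\to y$. The points
$\tau_{g,k}(y_k)$ lie in this neighbourhood and are zeros of $\psi_k$,
so they equal $y_k$.
\end{proof}

\section{Vector fields of negative weight}\label{sec_neg}

We write $\exp(s\delta)$, $s\in\C$, for the flow of a holomorphic vector
field $\delta$. Suppose that $\C^*$ acts holomorphically on a complex
manifold $Y$, with generator $\xi$, so that $e^s\cdot y=\exp(s\xi)y$.
A holomorphic function $f$ has {\bf weight} $d$ if $\xi f=d\cdot f$.
A vector field $\delta$ has weight $d$ if $[\xi,\delta]=d\cdot\delta$.

\begin{theorem}\label{zero}
Let $\C^*$ act holomorphically and properly on a connected complex
manifold $Y$ of dimension $n\geq2$, with compact quotient and with
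generator $\xi$. Let $B$ be a positive integer. Assume that
\begin{enumerate}
\item[(i)] all stabilizers have order at most $B$;
\item[(ii)] there are holomorphic functions $f_1,\dots,f_n$ of positive
weights with $df_1\wedge\dots\wedge df_n\not\equiv0$;
\item[(iii)] $\delta\not\equiv0$ is a holomorphic vector field of
weight $-B$.
\end{enumerate}
Then $\xi-\delta$ vanishes at some point of $Y$.
\end{theorem}

\begin{proof}
Replacing the $f_i$ by their powers, we may assume that they all have the
same weight $p$. Put $f=(f_1,\dots,f_n)$.

\step{1} We show that a general orbit of $\delta$ is complete and that
$f$ is polynomial on it.

Let $R_d$ be the space of holomorphic functions of weight $d$. By the
maximum principle, $R_0=\C$. If $g\in R_{-d}$ were nonzero, with $d>0$,
then $g^pf_1^d$ and $g^pf_2^d$ would be nonzero constants, contrary to
(ii). So there are no functions of negative weight. Since $\delta$ maps
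$R_d$ to $R_{d-B}$, a power of $\delta$ annihilates $f$. Moreover,
$\delta$ cannot be injective on all $R_d$ with $d>0$, because
$\dim R_p\geq2$. Choose a nonzero $q\in R_d$, $d>0$, with $\delta q=0$.

Let $\eta\geq0$ be a smooth function with compact support which is
positive somewhere on each orbit. Define $\rho$ by
$\rho(y)^{-1}=\int_{\C^*}\eta(u\cdot y)\,|u|\,d^\times u$, where
$d^\times u$ is the Haar measure. Then $\rho$ is smooth,
$\rho(u\cdot y)=|u|\rho(y)$, and $\rho:Y\to\R^{>0}$ is proper.
By homogeneity and compactness of the quotient,
\[ |q|\leq C\rho^d,\qquad |\delta(\rho^B)|\leq C. \]
Consider a trajectory of $\delta$, in any direction of complex time,
starting in $\{q\neq0\}$. Since $q$ is constant on it, $\rho$ is bounded
below. By the second inequality, $\rho$ is bounded above in finite time.
Hence $\delta$ is complete on $\{q\neq0\}$. For $y$ in this set, put
$y(s):=\exp(s\delta)y$. Then $f(y(s))$ is a polynomial in $s$.

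\step{2} We show that, for general $y$, the image $[y(s)]$ of $y(s)$ in
$Q:=Y/\C^*$ has a limit as $s\to\infty$.

Recall the local structure of a proper action (\cite{Ho}). A point with
stabilizer $\mu_m$ (the $m$-th roots of unity) is the centre of a
$\mu_m$-invariant ball $W$, transversal to the orbits, such that
$\C^*\times W\to Y$ is a Galois covering with group $\mu_m$ onto an
invariant open set. The charts $W/\mu_m$ make $Q$ a compact irreducible
complex space of dimension $n-1$.

The functions $f_i$ define a meromorphic map
$Q\dashrightarrow\PP^{n-1}$. Let $\Gamma\subset Q\times\PP^{n-1}$ be its
graph. Since $\dim\Gamma=n-1$, the fibres of $\Gamma\to\PP^{n-1}$ are
finite outside a proper analytic subset $\Sigma\subset\PP^{n-1}$. By (ii)
we can choose $y$ at which $q$, $\delta$, $f$ and
$df_1\wedge\dots\wedge df_n$ are all nonzero and $[f(y)]\notin\Sigma$.
Then the polynomial map $f(y(s))$ is nonconstant. Its projectivization
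extends to a map $c:\PP^1\to\PP^{n-1}$, with $c^{-1}(\Sigma)$ finite.

The compact analytic set
$\{(x,s)\in Q\times\PP^1:(x,c(s))\in\Gamma\}$ has finite fibres over all
but finitely many $s$. The curve $s\mapsto([y(s)],s)$, $s\in\C$, lies in
one of its irreducible components. This component dominates $\PP^1$,
so it is a compact curve. Its normalization is a finite branched cover
of $\PP^1$, and we have a holomorphic section of this cover over $\C$.
Such a section extends to $\infty$.

\step{3} Take a slice $W$ whose centre $w_0$ lies over
$\lim[y(s)]$, with stabilizer $\mu_m$. On $\C^*\times W$, with
coordinates $(u,w)$, we have $\xi=u\partial_u$. The field $u^B\delta$ is
$\C^*$-invariant, so
\[ \delta=u^{-B}\bigl(\beta(w)\,\xi+v(w)\bigr), \]
where $\beta$ is a holomorphic function and $v$ a holomorphic vector
field on $W$.

Substitute $s=\sigma^m$. For large $|\sigma|$, the curve $y(\sigma^m)$
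lifts to a holomorphic curve $(u(\sigma),w(\sigma))$ in $\C^*\times W$.
By Step 2, $w(\sigma)\to w_0$, so $w$ is holomorphic at $\sigma=\infty$.
Choose $i$ such that $f_i(y(s))$ is nonconstant. The identity
\[ f_i(y(\sigma^m))=u(\sigma)^pf_i(w(\sigma)) \]
shows that $u$ has a pole at $\infty$. Write
$u\sim\kappa\sigma^l$, with $\kappa\neq0$ and an integer $l\geq1$.
The curve is a trajectory of $\delta$, hence
\[ B\beta(w)=\frac{d(u^B)}{ds}\sim\frac{lB}{m}\,\kappa^B\sigma^{lB-m}. \]
The left-hand side is bounded, and $lB\geq m$ by (i). Therefore $lB=m$
and $\beta(w_0)\neq0$. Since $dw/d\sigma=O(\sigma^{-2})$, we also get
\[ v(w)=u^B\frac{dw}{ds}
=O(\sigma^m\cdot\sigma^{1-m}\cdot\sigma^{-2})\longrightarrow0. \]
Thus $v(w_0)=0$, and $\delta=\xi$ at any point $(u,w_0)$ with
$u^B=\beta(w_0)$.
\end{proof}

\section{Limits of Hopf manifolds}\label{sec_proof}

\subsection{The canonical bundle and the main theorem}

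We first reduce Theorem \ref{main} to a statement about sequences whose
contractions do not become infinitely strong.

\begin{theorem}\label{seq}
Let $I_k\to I$ be a $C^\infty$-convergent sequence of complex structures
on a compact manifold $M$. Assume that each $(M,I_k)$ is a Hopf manifold
and that $\inf_k\Jac(M,I_k)>0$. Then $(M,I)$ is a Hopf manifold.
\end{theorem}

Its proof occupies Subsections \ref{sub_fun}--\ref{sub_end}.

\begin{proposition}
Theorem \ref{seq} implies Theorem \ref{main}.
\end{proposition}

\begin{proof}
Any two points of a connected complex space are joined by a chain of
holomorphic discs, so we may assume that $S$ is a disc. Then the family is
smoothly trivial. The set $S'\subset S$ of parameters of Hopf fibres is
nonempty, and it is open by Theorem \ref{open}.

Since $H^2(\mathcal X,\Z)=0$, the relative canonical bundle is the
exponential of a class $\kappa\in H^1(\mathcal X,\calo)$. Let
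$\theta\in H^1(\mathcal X,\calo)$ be the image of a generator of
$H^1(\mathcal X,\Z)$. Denote their restrictions to $X_t$ by
$\kappa_t$ and $\theta_t$. We have $\theta_t\neq0$, because
$H^1(X_t,\R)$ injects into $H^1(X_t,\calo)$ on a compact complex manifold.
For $t\in S'$, formula \eqref{volume} shows that the canonical bundle of
$X_t$ is flat with monodromy $(\lambda_1\cdots\lambda_n)^{\pm1}$. The
kernel of the exponential map on $H^1(X_t,\calo)$ is $2\pi i\Z\theta_t$.
Therefore
\begin{equation}\label{ell}
\kappa_t=\ell(t)\,\theta_t,\qquad
|\Re\ell(t)|=-\log\Jac(X_t)>0\qquad(t\in S')
\end{equation}
for a unique number $\ell(t)$.

By Grauert's theorems (\cite[Chapter 10]{GR}), the sheaf $R^1\pi_*\calo$
is coherent, and outside a closed discrete set $D\subset S$ it is locally
free with fibres $H^1(X_t,\calo)$. Its quotient by torsion is a vector
bundle on $S$. The sections $\kappa$ and $\theta$ of this bundle are
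proportional on the nonempty open set $S'\setminus D$, hence everywhere.
So $\ell|_{S'\setminus D}$ extends to a meromorphic function $\ell$ on
$S$, with no poles outside $D$.

By \eqref{ell} and Theorem \ref{seq}, the set $S'\setminus D$ is closed in
the connected set $S\setminus D$. Thus $S'\supset S\setminus D$.
Now \eqref{ell} says that $\Re\ell$ has no zeros on $S\setminus D$,
so $\ell$ has no poles at all. Then Theorem \ref{seq} applies at the
points of $D$ as well.
\end{proof}

\subsection{Holomorphic functions on the limit}\label{sub_fun}

From now on we are in the situation of Theorem \ref{seq}, and we pass to
subsequences freely. Let $Y$ be the universal cover of $M$. For each $k$,
identify $(Y,I_k)$ with $\C^n\setminus0$ using normal coordinates. We
write them as $z_1,\dots,z_n$, although they depend on $k$. We may assume
that the same deck generator $\gamma$ is the contraction for every $k$.
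Let $\lambda_{j,k}$ be its eigenvalues, and take $h$ as in Subsection
\ref{sub_set}. We may assume that $\lambda_{j,k}\to\lambda_j$.
The bound on $\Jac$ gives $\lambda_j\neq0$.

\begin{claim}
We have $|\lambda_j|<1$ for all $j$.
\end{claim}

\begin{proof}
Suppose that $|\lambda_j|=1$. By Theorem \ref{PD}, the span of the
monomials $z^\alpha$ with $\lambda_k^\alpha=\lambda_{j,k}$ is
$\gamma^*$-invariant and contains a polynomial $f_k\neq0$ with
$\gamma^*f_k=\lambda_{j,k}f_k$. As $n\geq2$, this polynomial has zeros
in $Y$, and hence in $\{0\leq h\leq1\}$. Normalize $f_k$ to have
$L^2$-norm $1$ on this set. Claim \ref{montel} gives a nonzero
holomorphic function $f$ on $(Y,I)$ which has a zero and for which $|f|$
descends to $M$. This contradicts the maximum principle.
\end{proof}

Put $a_j:=-\log|\lambda_j|>0$ and $a:=(a_1,\dots,a_n)$. In a resonance
$\lambda_k^\alpha=\lambda_{j,k}$, the degree $|\alpha|$ is bounded
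independently of $k$. Discarding finitely many $k$, we may therefore
assume that
\begin{equation}\label{res}
\lambda_k^\alpha=\lambda_{j,k}\quad\Longrightarrow\quad
\langle a,\alpha\rangle=a_j .
\end{equation}
Let $w$ run over the discrete set of values $\langle a,\alpha\rangle$,
$\alpha\in\Z_{\geq0}^n$, and put
\[ V_{w,k}:=\operatorname{span}\{z^\alpha:\langle a,\alpha\rangle=w\}. \]
By \eqref{res}, this finite-dimensional space of $I_k$-holomorphic
functions is $\gamma^*$-invariant. Filtering it by the order of
vanishing at $0$, we see that the eigenvalues of $\gamma^*$ on it are the
numbers $\lambda_k^\alpha$ with $\langle a,\alpha\rangle=w$.

Apply Claim \ref{montel}, with the characteristic polynomial of
$\gamma^*$, to a basis of $V_{w,k}$ which is orthonormal for the
$L^2$-norm used there. After a diagonal extraction, these bases converge
for all $w$. Their limits are bases of $\gamma^*$-invariant spaces $V_w$
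of holomorphic functions on $(Y,I)$, with $\dim V_w=\dim V_{w,k}$.
All eigenvalues of $\gamma^*$ on $V_w$ have modulus $e^{-w}$. In
particular, the sum of the $V_w$ is direct. Translating a point into
$\{0\leq h\leq1\}$ by a power of $\gamma$, we obtain a bound for the
$m$-jet of any $f\in V_w$:
\begin{equation}\label{growth}
|j^m_yf|\leq C(1+|h(y)|)^Ce^{wh(y)}\qquad(y\in Y).
\end{equation}
Here the norm is pulled back from $M$, and $C$ depends on $f$ and $m$.

The next proof combines the jet counting of Siegel (\cite{Sie}) with a
comparison of Gram determinants, familiar from the theory of harmonic
functions of polynomial growth (\cite{CM}, \cite{Li}).

\begin{proposition}\label{indep}
There are functions $f_i\in V_{w_i}$, $w_i>0$, with
$df_1\wedge\dots\wedge df_n\not\equiv0$.
\end{proposition}

\begin{proof}
Put $F:=\bigoplus_{0<w\leq R}V_w$ and $N:=\dim F$. For large $R$ we have
$N\geq cR^n$. Here and below, the positive constants $c$ and $C$ do not
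depend on $R$ or $m$. Consider the Hermitian forms
\[ H_s(f):=\int_{\{h<s\}}|f|^2e^h\,d\mathrm{vol} \]
on $F$. They are finite by \eqref{growth}. We have $H_0\leq H_1$ and
$H_1(\gamma^*f)=e\,H_0(f)$. Hence the product of the eigenvalues of $H_0$
with respect to $H_1$ is
\begin{equation}\label{det}
e^{-N}|\det\gamma^*|_F|^2\geq e^{-(2R+1)N}.
\end{equation}

Suppose that the differentials of all functions from all $V_w$ have
maximal rank $r<n$. This rank is attained on a dense open set. Near a
point of this set, all our functions depend on only $r$ local coordinates.
Choose finitely many coordinate balls, relatively compact in $\{h<1\}$
and centred at such points, whose concentric balls of half the radius cover
$\{h=0\}$. Vanishing to order $m$ at all the centres imposes at most
$Cm^{n-1}$ linear conditions on $F$.

If $f\in F$ satisfies these conditions, the Schwarz lemma and the mean
value inequality give $|f|^2\leq C4^{-m}H_1(f)$ on $\{h=0\}$. By
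\eqref{growth}, $f\to0$ as $h\to-\infty$. So the same bound holds on
$\{h<0\}$ by the maximum principle, and $H_0(f)\leq C4^{-m}H_1(f)$.

Take $m=\lceil4R\rceil$. For large $R$ the number of conditions is less
than $N/2$. Then at least $N/2$ eigenvalues of $H_0$ with respect to $H_1$
are at most $C4^{-4R}$, and the others are at most $1$. Their product is
at most $(C4^{-4R})^{N/2}$. Since $4^2>e^2$, this contradicts
\eqref{det} for large $R$.
\end{proof}

\subsection{A proper $\C^*$-action on the limit}

Let $\ga\subset\R^n$ be the smallest subspace defined over $\mathbb Q$
which contains $a$. For $b\in\ga$, the number $\langle b,\alpha\rangle$
depends only on $w=\langle a,\alpha\rangle$; denote it by $b(w)$.
Consider the $I_k$-holomorphic vector field
\[ \xi_{b,k}:=\sum_jb_jz_j\frac{\partial}{\partial z_j}. \]
It is $\gamma$-invariant by \eqref{res}, and it acts on $V_{w,k}$ as
multiplication by $b(w)$.

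\begin{proposition}\label{torus}
Along a subsequence, the fields $\xi_{b,k}$ converge to commuting
holomorphic vector fields $\xi_b$ on $(M,I)$, linear in $b\in\ga$, with
$\xi_bf=b(w)f$ for $f\in V_w$. Moreover:
\begin{enumerate}
\item[(i)] if all $b_j$ are positive, then $\xi_b$ has no zeros;
\item[(ii)] if all $b_j$ are positive integers, then $\xi_b$ generates a
$\C^*$-action on $Y$, and the stabilizers in the unit circle have order at
most $\max_jb_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that the $L^2$-norms of $\xi_{b,k}$ on $M$ are unbounded. Divide
by these norms and apply Claim \ref{montel}. We get a nonzero holomorphic
vector field annihilating all $V_w$, contrary to Proposition \ref{indep}.
So the norms are bounded, and Claim \ref{montel}, applied to a basis of
$\ga$, gives the limits $\xi_b$.

For each $k$, the compact torus $T:=\ga/(\ga\cap\Z^n)$ acts on $Y$ by the
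maps $\exp(2\pi i\xi_{b,k})$. These actions converge to an action of $T$
by the maps $\exp(2\pi i\xi_b)$. By Claim \ref{fixed}, a closed subgroup
of $T$ which has a fixed point in the limit also has a fixed point for the
diagonal action on $\C^n\setminus0$. Applied to the closure of the image
of $\R b$, this gives (i). In case (ii), it shows that the group $\mu_m$
can have a fixed point only if $m$ divides some $b_j$.
\end{proof}

The rational subspace $\ga$ contains the positive vector $a$, so it
contains a vector $b$ whose entries are positive integers. Fix such a $b$
and put
\[ \xi:=\xi_b,\qquad\xi_k:=\xi_{b,k},\qquad B:=\max_jb_j. \]

A limit of proper actions need not be proper, so the next statement
requires an argument. We use Schwartzman's asymptotic cycles (\cite{Sc}).
They are computed from Lyapunov exponents on jets, in the spirit of the
theory of nonstationary normal forms (\cite{GK}).

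\begin{proposition}\label{proper}
The $\C^*$-action on $(Y,I)$ generated by $\xi$ is proper and has compact
quotient.
\end{proposition}

\begin{proof}
Put $\phi_t:=\exp(t\xi)$ for real $t$. The function
$\dot h:=\frac{d}{dt}\big|_{t=0}\,h\circ\phi_t$ descends to $M$. Let $\mu$
be an ergodic $\phi_t$-invariant probability measure on $M$, and put
$c:=\int\dot h\,d\mu$. In the first two steps we show that $c>0$.

\step{1} Let $J^m$ be the bundle of $m$-jets of holomorphic functions on
$(M,I)$. The flow acts on it by the algebra isomorphisms
$A_t(j^m_xg):=j^m_{\phi_tx}(g\circ\phi_{-t})$. Choose $x\in M$ at which
Theorem \ref{osel} holds for all $J^m$. By the Birkhoff theorem, we may
also assume that a lift $y\in Y$ of $x$ satisfies
\begin{equation}\label{birk}
h(\phi_ty)=ct+o(|t|)\qquad(t\to\pm\infty).
\end{equation}

Multiplication in $J^m$ and the projection $J^{m+1}\to J^m$ are bounded
and commute with $A_t$. Hence
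$E_\chi(x)\cdot E_{\chi'}(x)\subset E_{\chi+\chi'}(x)$, and the
projections respect the Oseledets decompositions. The operators equal to
$\chi$ on $E_\chi(x)$ are therefore compatible derivations of the algebras
$J^m_x$. Together they define a formal holomorphic vector field $\vartheta$
at $x$, which we lift to $y$. It vanishes at $y$, because it induces the
zero operator on $J^0_x=\C$.

\step{2} Let $f\in V_w$. Then $f\circ\phi_{-t}=e^{-tb(w)}f$, so
\eqref{growth} and \eqref{birk} give
\[ |A_t(j^m_yf)|=e^{-tb(w)}\,|j^m_{\phi_ty}f|
\leq e^{(cw-b(w))t+o(|t|)}\qquad(t\to\pm\infty). \]
Thus $j^m_yf\in E_{cw-b(w)}(x)$ for all $m$. In other words,
\[ \vartheta f=(cw-b(w))f=\xi_{ca-b}f \]
as formal power series at $y$. Apply this to the functions of Proposition
\ref{indep}. Their Jacobian is a nonzero power series, so $\vartheta$ is
the Taylor series of $\xi_{ca-b}$. Consequently $\xi_{b-ca}(y)=0$.
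If $c\leq0$, all entries of $b-ca$ are positive, and this contradicts
Proposition \ref{torus}(i). Hence $c>0$.

\step{3} By ergodic decomposition, $\dot h$ has positive integral for
every invariant probability measure. It follows that for some $t_0>0$
the function $h\circ\phi_{t_0}-h$ is positive on all of $M$. Otherwise
there would be arbitrarily long orbit segments on which $\dot h$ has
nonpositive average, and a weak limit of the uniform measures on them
would be an invariant measure with nonpositive integral.

By compactness of $M$, we get $h(\phi_ty)-h(y)\to\pm\infty$ as
$t\to\pm\infty$, uniformly in $y$. The unit circle changes $h$ by a bounded
amount. So the action is proper, and each orbit meets the compact set
$\{h=0\}$.
\end{proof}

\subsection{Convergence of coordinates}\label{sub_end}

The following proposition completes the proof of Theorem \ref{seq}.

\begin{proposition}
There is a biholomorphism $g:(Y,I)\to\C^n\setminus0$ which takes $\gamma$
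to a contraction.
\end{proposition}

\begin{proof}
{\bf Step 1:} We first construct a field of weight $-B$. The polynomial
vector fields on $\C^n$ of weight $-B$ with respect to $\xi_k$ are the
linear combinations, with constant coefficients, of those
$\partial/\partial z_j$ for which $b_j=B$. This space is
$\gamma^*$-invariant. Let $\delta_k$ be an eigenvector in it. Evaluating
at the origin, we see that its eigenvalue is one of the
$\lambda_{j,k}^{-1}$. Normalize $\delta_k$ to have $L^2$-norm $1$ on
$\{0\leq h\leq1\}$. By Claim \ref{montel}, we may assume that $\delta_k$
converges to a nonzero holomorphic vector field $\delta$ on $(Y,I)$.
It satisfies $[\xi,\delta]=-B\delta$.

By Proposition \ref{proper}, the stabilizers of the $\C^*$-action lie in
the unit circle. By Proposition \ref{torus}(ii), they have order at most
$B$. The functions of Proposition \ref{indep} have positive weights
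$b(w_i)$. So Theorem \ref{zero} applies, and the field $\zeta:=\xi-\delta$
has a zero $y_*\in Y$.

\step{2} We determine the weights of $\zeta$ at $y_*$. The field
$\zeta_k:=\xi_k-\delta_k$ on $\C^n$ is obtained from $\xi_k$ by the
translation along the constant vector $\delta_k/B$. Hence the maps
$\exp(2\pi it\zeta_k)$, $t\in\R/\Z$, form a circle action on $\C^n$
with exactly one fixed point $y_k$, at which the weights are
$b_1,\dots,b_n$.

Since $\zeta_k\to\zeta$ and $\zeta(y_*)=0$, these maps converge near
$y_*$, uniformly for $t\in[0,1]$, to the maps $\exp(2\pi it\zeta)$. By
Claim \ref{fixed}, $y_k\to y_*$ and the limit maps are holomorphically
linearizable. The characters of the tangent representations converge, so
the weights at $y_*$ are again $b_1,\dots,b_n$. Thus there are local
holomorphic coordinates $x_1,\dots,x_n$ centred at $y_*$ in which
\begin{equation}\label{lin}
\zeta=\sum_jb_jx_j\frac{\partial}{\partial x_j}.
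\end{equation}

\step{3} We show that the $x_j$ are limits of global coordinates. Put
\[ P_k:=\bigoplus_{b(w)\leq B}V_{w,k},\qquad
P:=\bigoplus_{b(w)\leq B}V_w. \]
These spaces are finite-dimensional, and we have bases of $P_k$
converging to a basis of $P$. Let $N_d$ be the number of multi-indices
$\alpha$ with $\langle b,\alpha\rangle=d$.

The field $\delta_k$ maps $P_k$ to the constants, so the translation of
Step 2 preserves $P_k$. Therefore $\zeta_k$ is diagonalizable on $P_k$,
and its eigenspace with eigenvalue $d$ has dimension $N_d$ for
$0\leq d\leq B$. The spectral projectors are polynomials in $\zeta_k$
with coefficients independent of $k$. So they converge, and the
eigenspaces of $\zeta$ on $P$ have the same dimensions $N_d$.

By \eqref{lin}, the space of all holomorphic germs $f$ at $y_*$ with
$\zeta f=d\cdot f$ also has dimension $N_d$. Restriction from $P$ to
germs is injective. Hence each $x_j$ belongs to $P$, and it is the limit
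of functions $x_{j,k}\in P_k$ with $\zeta_kx_{j,k}=b_jx_{j,k}$.

For large $k$, the polynomial map $(x_{1,k},\dots,x_{n,k})$ is a local
biholomorphism at $y_k$. It takes the $\C^*$-action generated by
$\zeta_k$ to the diagonal action with weights $b_j$. Both actions contract
$\C^n$ to their fixed points, so this map is an automorphism of $\C^n$.

Put $g_{j,k}:=x_{j,k}-x_{j,k}(0)$. The function
$\xi_kx_{j,k}-b_jx_{j,k}=\delta_kx_{j,k}$ is constant. Evaluating it at
the origin, we find $g_{j,k}=b_j^{-1}\xi_kx_{j,k}$. It follows that the
biholomorphisms
\[ g_k=(g_{1,k},\dots,g_{n,k}):(Y,I_k)\longrightarrow\C^n\setminus0 \]
converge to a holomorphic map $g:(Y,I)\to\C^n$. Its $j$-th component
belongs to $P$, has weight $b_j$, and differs from $x_j$ by a constant.
In particular, $g$ is a local biholomorphism at $y_*$.

\step{4} We finish with a Hurwitz argument. Let $\Omega_k$ and $\Omega$ be
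the pullbacks of the standard holomorphic volume form by $g_k$ and $g$.
Suppose that $\Omega$ has a zero. Since $\Omega\not\equiv0$, there is a
small closed holomorphic disc on which it vanishes only at the centre.
Let $e$ be a holomorphic frame of $\Lambda^nT^{1,0}(Y,I)$ near this disc.
The function $\Omega(e)$ has nonzero winding number on the boundary.
For large $k$, the functions $\Omega_k(e)$ have no zeros on the disc,
because $\Omega_k$ has none and $I_k\to I$. They converge to $\Omega(e)$,
which is a contradiction.

So $g$ is a local biholomorphism. Therefore, for any $y\in Y$ and all large
$k$, the map $g_k$ takes the value $g(y)$ at a point near $y$. Since the
$g_k$ are injective and omit $0$, the same is true of $g$. The open set
$g(Y)\subset\C^n\setminus0$ is the union of the $\C^*$-orbits through the
compact set $g(\{h=0\})$, so it is also closed. Hence
$g(Y)=\C^n\setminus0$.

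By the Hartogs theorem, $g\gamma g^{-1}$ extends to an automorphism of
$\C^n$ fixing $0$. The components of $g$ have positive weights, so they
lie in $\bigoplus_{w>0}V_w$. By \eqref{growth}, $g\to0$ as
$h\to-\infty$. Thus the iterates of $g\gamma g^{-1}$ converge to $0$
uniformly on every sphere centred at $0$, and by the maximum principle on
every ball. This means that $g\gamma g^{-1}$ is a contraction.
\end{proof}

\end{document}
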